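\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\thesection}{\Roman{section}}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}
\newtheorem{Lm}{Lemma}[section]
\newtheorem{Prop}[Lm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Null}{\operatorname{Null}}
\newcommand{\pf}[1]{\medskip\noindent{\bf Proof of #1.}}
\newcommand{\eop}{\hfill$\Box$\medskip}

\begin{document}

\title{Morse Theory for Harmonic Maps from Surfaces\\ in the Presence of Bubbles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:} {\it We prove that the Dirichlet energy of maps from a compact surface to a closed manifold $\cN$ satisfies the full Morse relations, at all energies and in all indices, as soon as its critical points are nondegenerate and do not meet the harmonic spheres of $\cN$. Nothing is assumed about the topology or the curvature of $\cN$. If $\dim\cN\ge5$, both conditions hold for a generic metric and generic boundary values, or after adding a generic potential when the surface is closed. The homology that appears in these relations is that of the space of maps into $K(\pi_1\cN,1)$, so the higher homotopy groups of $\cN$ do not contribute. In particular two stable solutions of the Dirichlet problem on a disc force a solution of index one, even when they are not homotopic.}

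\section{Introduction}
\subsection{General Framework and Main Results}

Throughout, $(\Sigma,h)$ is a compact connected oriented smooth surface, with or without boundary. The target $\cN$ is a closed connected smooth Riemannian manifold of dimension $n$, isometrically embedded in $\R^m$. Given $\gamma\in C^\infty(\p\Sigma,\cN)$ and $V\in C^\infty(\Sigma\times\cN)$, consider
\begin{equation}
E(u):=\int_\Sigma\Big[\frac12|du|_h^2+V(x,u)\Big]\,dvol_h\ ,\qquad u:\Sigma\to\cN,\quad u|_{\p\Sigma}=\gamma .
\end{equation}
The case of main interest is $V=0$, where the critical points are the harmonic maps. The potential is included because it provides generic perturbations when $\Sigma$ is closed.

A smooth critical point $u$ will be called a {\it solution}. The Hessian $Q_u$ of $E$ acts on the $W^{1,2}$ sections of $u^{-1}T\cN$ that vanish on $\p\Sigma$. We write $\cL_u$ for the associated Jacobi operator, and $\Ind(u)$, $\Null(u)$ for the Morse index and the nullity. A solution is {\it nondegenerate} if $\Null(u)=0$, and {\it strictly stable} if moreover $\Ind(u)=0$.

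For geodesics, the Morse relations tie the critical points and their indices to the homology of the path space. In dimension two their proof breaks down because harmonic spheres can split off, and such spheres exist whenever $\cN$ is not aspherical \cite{SU}. Da Lio, Gianocca and Rivi\`ere \cite{DGR} proved that index plus nullity is upper semicontinuous under bubble tree convergence. They proposed the Ginzburg--Landau relaxation as a way to bring such information to min-max solutions. Estimates of this kind concern a sum over a whole bubble tree, and they do not say whether there is a solution of given index on $\Sigma$ itself. We address the underlying question: {\it is there a Morse theory that counts only the maps defined on $\Sigma$, and what does it compute?}

Let $\Gamma:=\pi_1(\cN)$ and let $\kappa:\cN\to K(\Gamma,1)$ be the classifying map of the universal cover. Two continuous maps $u,u'$ with boundary values $\gamma$ are in the same {\it class} if $\kappa\circ u$ and $\kappa\circ u'$ are homotopic relative to $\p\Sigma$. Equivalently, $u$ and $u'$ are homotopic relative to $\p\Sigma$ on the $1$-skeleton of a triangulation. If $\Sigma$ is a disc or $\cN$ is simply connected, there is at most one class. For a class $\rho$ and $u\in\rho$, set
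\[
Z_\rho:=\begin{cases}\text{the centralizer of }u_*\pi_1(\Sigma)\text{ in }\Gamma&\text{if }\p\Sigma=\emptyset,\\ \{1\}&\text{if }\p\Sigma\ne\emptyset.\end{cases}
\]
The component of $\kappa\circ u$ in the space of maps to $K(\Gamma,1)$ with its boundary values is a $K(Z_\rho,1)$. Finally, let
\[
\cS\subset\cN\ \text{ be the union of the images of all nonconstant harmonic maps }S^2\to\cN .
\]
We fix a field $\K$ and put $b_j(Z_\rho):=\dim H_j(Z_\rho;\K)$.

\begin{Th}\label{th1}
Assume that every solution in the class $\rho$ is nondegenerate and has image disjoint from $\cS$. Then $\rho$ contains finitely many solutions below any given energy. The set of all solutions in $\rho$ can be partitioned into
\begin{itemize}
\item[i)] unpaired solutions, of which exactly $b_j(Z_\rho)$ have index $j$, for every $j\ge0$;
\item[ii)] pairs $\{u,u'\}$ with $\Ind(u')=\Ind(u)+1$ and $E(u')>E(u)$.
\end{itemize}
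In particular, for a series $Q$ with coefficients in $\{0,1,2,\dots,\infty\}$,
\begin{equation}\label{morse}
\sum_{u\in\rho\ \mathrm{solution}}t^{\Ind(u)}=\sum_{j\ge0}b_j(Z_\rho)\,t^j+(1+t)\,Q(t).
\end{equation}
If $\Sigma$ is a disc, the differences $E(u')-E(u)$ are bounded independently of the pair.
\end{Th}

No condition is imposed on the harmonic spheres themselves. They may be degenerate, branched or multiply covered. Since two surfaces in general position are disjoint in dimension five, one expects the hypothesis to be generic there. Our second result confirms this.

\begin{Th}\label{th2}
Let $n\ge5$, and assume that the nonconstant harmonic spheres of $\cN$ have at most countably many distinct images. Then the hypothesis of Theorem~\ref{th1} holds in every class
\begin{itemize}
\item[i)] for $V=0$ and a residual set of $\gamma\in C^\infty(\p\Sigma,\cN)$, if $\p\Sigma\ne\emptyset$;
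\item[ii)] for a residual set of $V\in C^\infty(\Sigma\times\cN)$, if $\p\Sigma=\emptyset$.
\end{itemize}
\end{Th}

The countability assumption holds for a generic metric on any closed manifold of dimension at least four. Indeed, every nonconstant harmonic sphere is a branched cover of a prime minimal sphere or projective plane. By Moore's bumpy metric theorem \cite{Mo1,Mo2} these are generically nondegenerate, hence isolated, modulo conformal reparametrizations.

We list three consequences, under the hypothesis of Theorem~\ref{th1}.
\begin{itemize}
\item A class that contains $q$ stable solutions contains at least $q-1$ solutions of index one. The stable solutions may lie in different homotopy classes.
\item If $\p\Sigma\neq\emptyset$, or if $\cN$ is simply connected, the right side of (\ref{morse}) is $1+(1+t)Q(t)$, however large the homology of the space of maps may be.
\item If $\Sigma$ is closed and $\Gamma=\mathbb Z/2$, every class contains solutions of every Morse index.
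\end{itemize}

Without nondegeneracy we obtain the index bounds expected from min-max theory, for a single map and with no contribution from bubbles.

\begin{Th}\label{th3}
Assume only that no solution in the class $\rho$ meets $\cS$. Let $j\ge0$. Suppose either that $b_j(Z_\rho)\ne0$, or that $j=1$ and $\rho$ contains two strictly stable solutions. Then $\rho$ contains a solution $u$ with
\[
\Ind(u)\le j\le\Ind(u)+\Null(u).
\]
\end{Th}

The existence of a minimizer in each class is classical \cite{Lem,SU}. To our knowledge, Morse inequalities were previously available only when bubbling is ruled out by the target, as in Uhlenbeck \cite{Uh} and, for minimal surfaces, Jost and Struwe \cite{JS}, or by a restriction on energy or index. Results below a bubbling threshold include those of Brezis and Coron \cite{BrCo}, Benci and Coron \cite{BeCo}, and Chang \cite{Cha}. The idea of seeking a partial Morse theory for generic metrics is due to Moore \cite{Mo2}, who works with the $\alpha$-energy of Sacks and Uhlenbeck.

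For the Ginzburg--Landau relaxation with values in round spheres, the absence of necks was proved by Lin and Wang \cite{LW}, and index stability by Da Lio and Gianocca \cite{DG}. See also \cite{Li} for the energy identity. Karpukhin and Stern \cite{KS1,KS2} obtained min-max harmonic maps from families of constants that contract at bounded relaxed energy, and Stern \cite{St} studied mountain passes between homotopy classes. These constructions are precursors of Proposition~\ref{top} below, which determines all the homology that survives at bounded energy and is the main new ingredient.

\medskip
\noindent{\bf The role of the relaxation:} The $\alpha$-energy penalizes concentration. It therefore sees the whole space of maps into $\cN$, but its critical points can develop long necks and lose energy \cite{LiW}. The Ginzburg--Landau term favours concentration. This has two effects. It gives a good sign in the Pohozaev identity, so that bubbles must touch the limit map. It also lets a bubble shrink and disappear at bounded cost, so that only the fundamental group is remembered.

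\medskip
The results have the following limits. We do not treat the $2$-form term of the general Lagrangians of \cite{DGR}. We do not claim that the hypothesis is generic for $n\le4$, or for $V=0$ on closed surfaces. It always fails for targets such as round spheres, where $\cS=\cN$.

\subsection{Description of the steps in the proof of Theorem~\ref{th1}}

Let $E_\ep$ be the relaxation of $E$ defined in (\ref{GL}). It lives on an affine Hilbert space, and classical Morse theory applies to it. We fix an energy level $c$, let $\ep\to0$, and only then let $c\to\infty$.

The first step is {\bf compactness}. If critical points of $E_\ep$ concentrate at a point $p$, then a nonconstant harmonic sphere passes through $u(p)$, where $u$ is the weak limit. Under our hypothesis there is thus no concentration. A perturbation argument then puts the critical points of $E_\ep$ below level $c$ in bijection with the solutions, and this bijection preserves the index.

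The second step is to compute the {\bf homology of the sublevel sets}. On a disc they contract at bounded cost by a version of Alexander's trick. On a general surface, a map of bounded energy has small energy on one of finitely many disjoint regions. There it can be deformed to agree with one of finitely many fixed maps. This covers the sublevel set, up to homotopy, by spaces of maps on simpler surfaces. When $\Sigma$ is closed, the combinatorics of this cover is Milnor's model of $K(Z_\rho,1)$.

\medskip
{\bf Plan of the paper:} Section II fixes notation. Sections III and IV carry out the two steps above. Theorems~\ref{th1} and~\ref{th3} are proved in Section V, and Theorem~\ref{th2} in Section VI. Two technical lemmas are in the appendices.

\section{Preliminaries and Notations}
\subsection{The Ginzburg--Landau relaxation}

Let $d(y):=\operatorname{dist}(y,\cN)$. Choose $\delta_0>0$ such that the nearest point projection $\Pi$ is smooth on $\{d<2\delta_0\}$. Fix a smooth function $F$ on $\R^m$, positive outside $\cN$, with $F=d^2/2$ on $\{d\le\delta_0\}$ and $F(y)=|y|^2$ for large $|y|$. Thus $C^{-1}d^2\le F\le Cd^2$.

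Near $\cN$, the matrix $D^2F=\nabla d\otimes\nabla d+d\,D^2d$ differs by $O(d)$ from the projection onto the normal space at $\Pi(y)$. Hence
\begin{equation}\label{hess}
D^2F\ge-C\,d\quad\text{on }\{d\le\delta_0\},\qquad D^2d\ge-C\quad\text{on }\{0<d\le\delta_0\}.
\end{equation}
Adding a constant, we assume $V\ge0$. We extend $V$ to a smooth nonnegative compactly supported function on $\Sigma\times\R^m$, with $V(x,y)=V(x,\Pi(y))$ for $d(y)\le\delta_0$. On $\cH:=\{u\in W^{1,2}(\Sigma,\R^m):u|_{\p\Sigma}=\gamma\}$ define
\begin{equation}\label{GL}
E_\ep(u):=\int_\Sigma\Big[\frac12|du|_h^2+\frac{F(u)}{\ep^2}+V(x,u)\Big]\,dvol_h .
\end{equation}
This functional is smooth and coercive, and its gradient is a compact perturbation of the identity. So it satisfies the Palais--Smale condition and has Fredholm Hessians. With the convention $\Delta=\operatorname{div}\nabla$, its critical points solve
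\[
\Delta_hu=\ep^{-2}\nabla F(u)+\nabla_yV(x,u).
\]
They are smooth, and by the maximum principle they are bounded independently of $\ep$.

\subsection{Known results and the class of a relaxed map}

We use the following facts.
\begin{itemize}
\item[(F1)] A map in $W^{1,2}(\Sigma,\cN)$ with smooth boundary values that solves the Euler--Lagrange equation of $E$ outside a finite set is a smooth solution. Indeed points have zero capacity, so it is a weak solution. Weak solutions are continuous up to the boundary \cite{Hel,Riv,MS}, hence smooth.
\item[(F2)] Nonconstant harmonic spheres have energy at least some $e_0>0$ \cite{SU}. A harmonic map from a disc with constant boundary values is constant \cite{Lem}. By (F1) and conformal invariance, these statements apply to finite energy harmonic maps from the plane and from a half-plane.
\item[(F3)] For Lipschitz $\gamma$, every map in $W^{1,2}(\Sigma,\cN)$ with trace $\gamma$ has a class. It is read from the restriction to a generic $1$-skeleton, and it contains a Lipschitz map. If $u_k\rightharpoonup u$ in $W^{1,2}$, then $u_k$ has the class of $u$ for large $k$ \cite{Wh}.
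\end{itemize}

The set of $\cN$-valued maps in $\cH$ with $E\le c$ is compact in $L^2$. By (F3) the classes divide it into finitely many compact pieces. By weak compactness, $\{E_\ep\le c\}$ lies in any given $L^2$-neighbourhood of this set once $\ep$ is small. We give each element of $\{E_\ep\le c\}$ the class of the nearest piece. For small $\ep$ this class is locally constant on $\{E_\ep\le c\}$, and the definitions for two given values of $c$ agree. It passes to weak limits as $\ep\to0$.

\subsection{Rescalings}

We cover $\Sigma$ by finitely many conformal charts onto discs or half-discs, in which $h=a\,|dx|^2$. A {\it rescaling} of a critical point $u$ of $E_\ep$ is a map $v(y)=u(x_0+sy)$ with $0<s\le1$. It satisfies
\begin{equation}\label{resc}
\Delta v=a\,\big[\sigma^{-2}\nabla F(v)+s^2\nabla_yV\big],\qquad\sigma:=\ep/s .
\end{equation}
If $E_\ep(u)\le c$, then $\int|\nabla v|^2+\sigma^{-2}F(v)\le Cc$.

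\section{Proof of the absence of bubbles}

The goal of this section is the following statement, which requires no genericity.

\begin{Prop}\label{comp}
Let $\ep_k\to0$ and let $u_k$ be critical points of $E_{\ep_k}$ with $E_{\ep_k}(u_k)\le c$. A subsequence converges weakly to a solution $u$. Either $u(\Sigma)\cap\cS\ne\emptyset$, or this subsequence converges in $C^1(\Sigma)$ with $\Delta_hu_k$ uniformly bounded.
\end{Prop}

We shall use the Pohozaev identity on a coordinate disc $B_s$. It is obtained by multiplying the equation by $x\cdot\nabla u$. In the coordinates $x=e^{t+i\theta}$, at $e^t=s$, it reads
\begin{equation}\label{poho}
\begin{split}
\frac12\int_0^{2\pi}\big(|u_t|^2-|u_\theta|^2\big)\,d\theta={}&\frac{s^2}{\ep^2}\int_0^{2\pi}aF(u)\,d\theta-\frac1{\ep^2}\int_{B_s}(2a+x\cdot\nabla a)F(u)\,dx\\
&+\int_{B_s}a\,\nabla_yV\cdot(x\cdot\nabla u)\,dx .
\end{split}
\end{equation}

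\subsection{Blow-up}

Consider rescalings $v_k$ of $u_k$ with $\sigma_k\to0$. Wherever $\nabla v_k$ is locally bounded, Lemma~\ref{dist} shows that $\Delta v_k$ is locally bounded, up to the boundary. A subsequence then converges there in $C^1_{loc}$. Since $\nabla F(v_k)$ is normal to $\cN$ at $\Pi(v_k)$, the limit is an $\cN$-valued harmonic map if $s_k\to0$. It solves the Euler--Lagrange equation of $E$ if $s_k=1$.

\begin{Lm}\label{blow}
Let $v_k$ be rescalings of $u_k$, and let $y_k$ be a bounded sequence with $|\nabla v_k(y_k)|\to\infty$. After passing to a subsequence and moving $y_k$ by $o(1)$, there are $\lambda_k\to0$ such that $v_k(y_k+\lambda_k\,\cdot)$ converges in $C^1_{loc}(\R^2)$ to a nonconstant harmonic map of finite energy. Moreover $\sigma_k/\lambda_k\to0$, and the distance from $y_k$ to the boundary, divided by $\lambda_k$, tends to infinity.
\end{Lm}

\pf{Lemma~\ref{blow}} By the usual point selection we may move $y_k$ by $o(1)$ so that, with $\lambda_k:=|\nabla v_k(y_k)|^{-1}\to0$, the maps $w_k:=v_k(y_k+\lambda_k\,\cdot)$ satisfy $|\nabla w_k|\le2$ on balls of radii tending to infinity. We may assume that $\sigma_k/\lambda_k\to\sigma\in[0,\infty]$.

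The Laplacians $\Delta w_k$ are locally bounded. This follows from (\ref{resc}) if $\sigma>0$, and from Lemma~\ref{dist} if $\sigma=0$. So a subsequence converges in $C^1_{loc}$ to a bounded map $w$ of finite energy with $|\nabla w(0)|=1$. Its domain is the plane or a closed half-plane, and in the second case $w$ is constant on the boundary.

If $\sigma=\infty$, then $w$ is a bounded harmonic function, hence constant. If $0<\sigma<\infty$, then $\Delta w=a\sigma^{-2}\nabla F(w)$ with $a$ constant, and $\int F(w)<\infty$. Apply (\ref{poho}) to $w$ on large discs, or on half-discs centred on the boundary, whose flat side contributes nothing. The integrals over the circles tend to zero along a sequence of radii. So $F(w)=0$, and $w$ is again a bounded harmonic function, hence constant.

Therefore $\sigma=0$ and $w$ is a harmonic map into $\cN$. By (F2) its domain is the plane.\eop

Each point of gradient blow-up thus absorbs energy at least $e_0$. Consequently any sequence of rescalings with $\sigma_k\to0$ has a subsequence converging in $C^1_{loc}$ outside a finite set. By (F1) the limit is smooth across this set.

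\subsection{The necks}

The next lemma follows the method of Parker \cite{Par} and of Lin and Wang \cite{LW}.

\begin{Lm}\label{neck}
For every $c$ there are $\delta_1>0$ and $C$ with the following property. Let $u$ be a critical point of $E_\ep$ with $E_\ep(u)\le c$, and let $B_{2R}$ be a coordinate disc in the interior of $\Sigma$. Assume that $r<R\le\delta_1$, that $\ep\le\delta_1r$, and that $|x|\,|\nabla u|\le\delta\le\delta_1$ for $r/2\le|x|\le2R$. Then
\[
\operatorname*{osc}_{r\le|x|\le R}u\le C\,\big(\delta+R^{1/4}+\ep/r\big).
\]
\end{Lm}

\pf{Lemma~\ref{neck}} Let $T_1=\log r\le t\le T_2=\log R\le0$ and $\sigma(t):=\ep e^{-t}$. Lemma~\ref{dist}, applied at the scale $|x|/2$, gives
\begin{equation}\label{dneck}
d(u)\le C\sigma^2(\delta^2+\sigma).
\end{equation}
The equation is $u_{tt}+u_{\theta\theta}=a\sigma^{-2}\nabla F(u)+ae^{2t}\nabla_yV$, and $a_\theta=O(e^t)$. Put $\Theta(t):=\int_0^{2\pi}|u_\theta|^2\,d\theta$. Using (\ref{hess}), (\ref{dneck}) and Wirtinger's inequality, we find for small $\delta_1$
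\[
\Theta''\ge2\int|u_{\theta\theta}|^2\,d\theta+2\int a\sigma^{-2}D^2F(u)(u_\theta,u_\theta)\,d\theta-Ce^t\ge\Theta-Ce^{t/2}.
\]
By the maximum principle,
\[
\Theta(t)\le2\pi\delta^2\big(e^{T_1-t}+e^{t-T_2}\big)+Ce^{t/2}.
\]
In (\ref{poho}) the second term on the right is nonpositive for small $s$. The first is at most $C\sigma^2$ by (\ref{dneck}), and the third is at most $Ce^{2t}$ by the Cauchy--Schwarz inequality. Hence
\[
\int_0^{2\pi}|u_t|^2\,d\theta\le\Theta+C\sigma^2+Ce^{2t}.
\]
The mean value $\bar u(t)$ over the circle therefore satisfies $|\bar u'|\le C(\Theta^{1/2}+\sigma+e^t)$. The integral of the right side over $[T_1,T_2]$ is at most $C(\delta+R^{1/4}+\ep/r)$. The oscillation on each circle is at most $\pi\delta$.\eop

\subsection{Proof of Proposition~\ref{comp}}

By the remark after Lemma~\ref{blow}, the weak limit $u$ is a solution. If $du_k$ is uniformly bounded, the second alternative follows from Lemma~\ref{dist}.

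Otherwise Lemma~\ref{blow} gives, along a subsequence, points $x_k\to p$ and scales $\lambda_k\gg\ep_k$ at which a nonconstant harmonic sphere forms. If $p$ is an interior point, let $R_k$ be a fixed small radius. If $p\in\p\Sigma$, let $R_k$ be the coordinate distance from $x_k$ to $\p\Sigma$. In both cases $\lambda_k\ll R_k$.

Call a scale $s_k$ with $\lambda_k\ll s_k\ll R_k$ {\it active} if $s_k\max_{|x-x_k|=s_k}|\nabla u_k|$ is bounded away from zero. At such a scale, either the limit is nonconstant or there is a blow-up point on the unit circle. So for some $K$ the annulus $s_k/K<|x-x_k|<Ks_k$ carries energy at least $e_0/2$. After finitely many extractions of subsequences we obtain scales
\[
\lambda_k=s_k^0\ll s_k^1\ll\dots\ll s_k^L=R_k
\]
with no active scale strictly between two consecutive ones, along any subsequence. This means that
\[
\lim_{K\to\infty}\ \limsup_{k\to\infty}\ \sup\big\{|x-x_k|\,|\nabla u_k(x)|\ :\ Ks_k^i\le|x-x_k|\le s_k^{i+1}/K\big\}=0 .
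\]
Let $w^i$ be the limit of $u_k(x_k+s_k^i\,\cdot)$. For $i<L$ it is a harmonic sphere, possibly constant, and Lemma~\ref{neck} gives $w^i(\infty)=w^{i+1}(0)$.

Moreover $w^L(0)=u(p)$. This is clear if $p$ is interior. If $p\in\p\Sigma$, then $w^L$ is a harmonic map from a half-plane with boundary value $\gamma(p)$, so it is constant by (F2).

Since $w^0$ is nonconstant, there is a largest $i<L$ for which $w^i$ is nonconstant. This sphere passes through $u(p)$.\eop

\section{The homology of the sublevel sets}

Fix a sequence $\ep_k\to0$. For $k$ large, depending on $c$, let $X_k^c(\rho)$ be the part of $\{E_{\ep_k}<c\}$ in the class $\rho$.

To pass to the limit in $k$ we fix a nonprincipal ultrafilter $\cU$ on the integers. For $\K$-vector spaces $W_k$, the ultraproduct $\prod_\cU W_k$ is the space of sequences modulo those that vanish on a set of $\cU$. It is a vector space over the field $\widehat\K:=\prod_\cU\K$. This construction is exact. If $\dim W_k=q<\infty$ for large $k$, the result has dimension $q$. For $Y\subset\cH$ put
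\[
M_j^c(Y,\rho):=\prod\nolimits_\cU H_j\big(Y\cap X_k^c(\rho);\K\big),\qquad\bH_j(Y,\rho):=\varinjlim_{c\to\infty}M_j^c(Y,\rho).
\]
So a sequence of cycles of bounded energy is zero in $\bH_j$ when it bounds chains of bounded energy, for all $k$ in a set of $\cU$.

\begin{Prop}\label{top}
For all $\Sigma$, $\cN$, $\gamma$, $V$ and every class $\rho$, one has $\bH_j(\cH,\rho)\cong H_j(Z_\rho;\widehat\K)$.
\end{Prop}

A {\it bounded homotopy} at level $c$ is a sequence of homotopies of $\{E_{\ep_k}<c\}$, defined for large $k$, that start at the inclusion and stay in $\{E_{\ep_k}<C\}$ with $C$ independent of $k$. It preserves classes. The groups $\bH_j$ do not depend on the bounded term $V$, and they are invariant under bi-Lipschitz changes of $\Sigma$. In this section we therefore take $V=0$, allow corners, and only assume that $\gamma$ is Lipschitz. We often write $\ep$ for $\ep_k$.

\subsection{The disc}

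\begin{Lm}\label{disc}
Let $\Sigma$ be the flat unit disc and let $\gamma$ be null-homotopic. There is $C_0$ such that, whenever $\ep\le1$ and $\ep^2c\le1$, the set $\{E_\ep<c\}$ contracts to a point inside $\{E_\ep<c+C_0\}$.
\end{Lm}

\pf{Lemma~\ref{disc}} Let $g:[0,1]\times S^1\to\cN$ be Lipschitz, with $g(0,\cdot)=\gamma$ and $g(1,\cdot)$ equal to a constant $y_0$. The contraction has four stages.

First extend $u$ by $\gamma(x/|x|)$ outside the disc and replace it by $u(x/s)$, with $s$ going from $1$ to $1/4$.

Next let $\varphi:[1/4,1]\to[0,1]$ be Lipschitz, with $\varphi(1/4)=\varphi(1)=0$ and $\varphi(1/2)=1$. On $\{|x|\ge1/4\}$ use the maps $g(\tau\varphi(|x|),x/|x|)$, for $0\le\tau\le1$. These two stages add at most a constant to the energy. The resulting map is independent of $u$ outside $B_{1/2}$, and equals $y_0$ on $\p B_{1/2}$.

Let $w$ be its restriction to $B_{1/2}$, extended by $y_0$. On $B_{1/2}$ replace $w$ by $w(x/s)$, with $s$ going from $1$ to $\ep$. The Dirichlet energy is unchanged and the potential energy does not increase.

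Finally use $y_0+\tau\,(w(x/\ep)-y_0)$ on $B_{1/2}$, with $\tau$ going from $1$ to $0$. The Dirichlet energy does not increase. Since $F(y)\le C|y-y_0|^2\le C'(1+F(y))$, the potential energy is at most
\[
C\int_{B_{1/2}}|w-y_0|^2\,dx\le C''(1+\ep^2c).
\]
The final map is independent of $u$.\eop

This proves Proposition~\ref{top} for the disc. If $\gamma$ is not null-homotopic there is no class, and each sublevel set is empty for small $\ep$.

\subsection{Freezing a map on a patch}

Assume that $\Sigma$ is not a disc. If $\p\Sigma\ne\emptyset$, fix a band $[0,1]\times[0,1]\subset\Sigma$ that meets $\p\Sigma$ along $\{0,1\}\times[0,1]$ and does not separate $\Sigma$. A {\it region} is then a strip $[0,1]\times[s,s']$ with $0<s<s'<1$. If $\Sigma$ is closed, a region is a closed coordinate disc.

A {\it patch} is a pair $(\omega,v)$, where $\omega$ is a region and $v:\omega\to\cN$ is Lipschitz and equal to $\gamma$ on $\omega\cap\p\Sigma$. It defines the closed affine subspace
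\[
Y(\omega,v):=\{u\in\cH\ :\ u=v\text{ on }\omega\}.
\]

\begin{Lm}\label{freeze}
For every $c$ there are finitely many disjoint patches, independent of $k$, and a bounded homotopy at level $c$ that ends in the union of the corresponding spaces $Y(\omega,v)$. If $\Sigma$ is closed, the patches can be placed in any given nonempty open set, and the homotopy changes no map outside this set.
\end{Lm}

\pf{Lemma~\ref{freeze}} If $\p\Sigma\ne\emptyset$, we first push $u$ inwards, as in the first stage of Lemma~\ref{disc}. After increasing $c$, we may then assume that all our maps equal one fixed Lipschitz $\cN$-valued map on a collar $\mathcal C$ of $\p\Sigma$. Let $\vartheta$ be a cutoff function supported in $\mathcal C$ away from its inner edge, and equal to $1$ on a thinner collar $\mathcal C'$. If $\Sigma$ is closed, put $\vartheta=0$ and $\mathcal C=\mathcal C'=\emptyset$.

Let $e_1>0$ be a small constant, fixed below independently of the number of regions. Choose $K>4c/e_1$ disjoint regions $\Omega_i$ in the band or in one chart, and smaller regions $\Omega_i'$ in their relative interiors. Let $E^i(u)$ be the part of $E_\ep(u)$ carried by $\Omega_i$. Every $u$ under consideration has $E^i(u)\le e_1/4$ for some $i$.

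\medskip
\noindent{\bf Step 1: smoothing.} We mollify and project, as in \cite{ScU}. Let $\chi:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,e_1/2]$ and to $0$ on $[e_1,\infty)$. Let $\psi_i$ be a smooth cutoff function, compactly supported in the interior of $\Omega_i\setminus\p\Sigma$ and equal to $1$ on $\Omega_i'\setminus\mathcal C'$. For $0\le\tau\le1$ and a standard mollifier $\phi$, set
\[
r(x):=\tau\,r_0\sum_i\chi(E^i(u))\,\psi_i(x),\qquad y(x):=\int_{B_1}u\big(x+r(x)z\big)\,\phi(z)\,dz .
\]
We take $r_0>0$ independent of $k$ and $u$, and so small that $|\nabla r|\le1/2$. We also require that the discs $B_{r(x)}(x)$ stay in $\Omega_i$, and in $\mathcal C$ when $\vartheta(x)\ne0$.

The maps $x\mapsto x+r(x)z$, $|z|\le1$, are uniformly bi-Lipschitz. Hence $\|\nabla y\|_{L^2}^2\le Cc$ and $\int_{\{r\le2\ep\}}|y-u|^2\le C\ep^2c$. It follows that
\begin{equation}\label{moll}
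\int_{\{r\le2\ep\}}d(y)^2\le C\ep^2c .
\end{equation}
At a point where $r=r(x)\ge\ep$, Poincar\'e's inequality gives
\[
d(y(x))^2\le C\int_{B_r(x)}\big(|\nabla u|^2+r^{-2}d(u)^2\big)\le Ce_1 .
\]
We fix $e_1$ so that the right side is less than $\delta_0^2$. Where $\vartheta\ne0$ we have $d(y)\le Cr_0<\delta_0$, after decreasing $r_0$.

Let $\beta_0$ be a smooth function with values in $[0,1]$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Then
\[
\hat u:=y+\beta\,(\Pi(y)-y),\qquad\beta:=\vartheta+(1-\vartheta)\,\beta_0(r/\ep),
\]
is well defined. It depends continuously on $(u,\tau)$ and equals $u$ for $\tau=0$. It is $\cN$-valued where $r\ge2\ep$, and everywhere
\[
d(\hat u)\le d(y),\qquad|\nabla\hat u|\le C\big(1+|\nabla y|+\ep^{-1}d(y)\,\mathbf 1_{\{r\le2\ep\}}\big).
\]
By (\ref{moll}) this is a bounded homotopy.

Suppose now that $\tau=1$, $2\ep\le r_0$ and $E^i(u)\le e_1/2$. Then $\hat u|_{\Omega_i'}$ is $\cN$-valued, with a Lipschitz constant $L$ independent of $u$ and $k$. It depends continuously on $u$ in the uniform norm.

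\medskip
\noindent{\bf Step 2: choosing among finitely many maps.} The $L$-Lipschitz maps $\Omega_i'\to\cN$ that equal $\gamma$ on $\Omega_i'\cap\p\Sigma$ form a compact set for the uniform norm. Choose a finite $\delta_0/2$-net $\{v_{i\alpha}\}$ in it. Choose cutoff functions $\varphi_{i\alpha}$ with disjoint supports in the relative interior of $\Omega_i'$, each equal to $1$ on a region $\omega_{i\alpha}$.

Choose continuous weights $\mu_{i\alpha}(u)\in[0,1]$ with two properties:
\begin{itemize}
\item $\mu_{i\alpha}$ is supported where $E^i(u)<e_1/2$ and $\|\hat u-v_{i\alpha}\|_{C^0(\Omega_i')}<\delta_0$;
\item $\mu_{i\alpha}=1$ where $E^i(u)\le e_1/4$ and $\|\hat u-v_{i\alpha}\|_{C^0(\Omega_i')}\le\delta_0/2$.
\end{itemize}
Whenever $\mu_{i\alpha}(u)>0$, replace $\hat u$ on the support of $\varphi_{i\alpha}$ by
\[
\Pi\big(\hat u+\tau\,\mu_{i\alpha}(u)\,\varphi_{i\alpha}\,(v_{i\alpha}-\hat u)\big),\qquad0\le\tau\le1 .
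\]
These maps are $\cN$-valued and uniformly Lipschitz, so this homotopy is bounded as well. For every $u$ some weight $\mu_{i\alpha}(u)$ equals $1$, and the final map then lies in $Y(\omega_{i\alpha},v_{i\alpha})$.\eop

\subsection{Proof of Proposition~\ref{top}}

\noindent{\bf The chain complex of a family of patches.} Let $(\omega_i,v_i)$ be finitely many disjoint patches, with associated spaces $Y_i$. For a nonempty set $I$ of indices put $Y_I:=\bigcap_{i\in I}Y_i$. Let $\Sigma_I$ be the closure of $\Sigma\setminus\bigcup_{i\in I}\omega_i$. Then $Y_I$ is the space $\cH$ of the surface $\Sigma_I$, with the boundary values given by $\gamma$ and the $v_i$. Let $T_I$ be the set of classes on $\Sigma_I$ that give the class $\rho$ when the $v_i$ are glued back.

Every component of $\Sigma_I$ has boundary, and at most one is not a disc. Suppose the proposition is known for that component. Lemma~\ref{disc} contracts the other factors, and only finitely many classes occur at each level. So $\bH_q(Y_I,\rho)=0$ for $q>0$, and $\bH_0(Y_I,\rho)$ has basis $T_I$.

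The sets $Y_I\cap X_k^c(\rho)$ are open subsets of closed affine subspaces. They and their finite unions are therefore absolute neighbourhood retracts, and the Mayer--Vietoris spectral sequence applies to the closed cover by the $Y_i\cap X_k^c(\rho)$. Ultraproducts and direct limits are exact. Hence $\bH_*(\bigcup_iY_i,\rho)$ is the homology of the complex
\begin{equation}\label{cx}
C_p=\bigoplus_{|I|=p+1}\widehat\K[T_I],
\end{equation}
whose differential is the alternating sum of the gluing maps $T_I\to T_{I\setminus\{i\}}$.

\medskip
\noindent{\bf Case 1: $\p\Sigma\ne\emptyset$.} We argue by induction on the first Betti number, starting from the disc. The surface $\Sigma_I$ consists of discs and of one surface with smaller first Betti number, so (\ref{cx}) is available.

Fix a Lipschitz map $u_0\in\rho$. Call $i$ {\it admissible} if $v_i$ is homotopic to $u_0|_{\omega_i}$ relative to $\omega_i\cap\p\Sigma$. By homotopy extension, $T_I$ is nonempty exactly when every $i\in I$ is admissible.

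In that case $T_I$ has one element. Indeed, two maps of class $\rho$ have equivariant lifts to the universal covers that agree over $\p\Sigma$. If the maps agree on a strip, the lifts agree over it, because the strip is connected and meets $\p\Sigma$. The universal cover of $K(\Gamma,1)$ is contractible. So the compositions with $\kappa$ are homotopic relative to $\p\Sigma$ and the strips.

Thus (\ref{cx}) is the chain complex of the simplex spanned by the admissible indices. By Lemma~\ref{freeze}, for a suitable family of patches the map $M_*^c(\cH,\rho)\to\bH_*(\cH,\rho)$ factors through the homology of this simplex. Since $c$ is arbitrary and $u_0$ defines a nonzero element of $\bH_0$, we conclude that $\bH_*(\cH,\rho)$ is the homology of a point.

\medskip
\noindent{\bf Case 2: $\p\Sigma=\emptyset$.} By Case 1, (\ref{cx}) is available. Apply Lemma~\ref{freeze} with $c=1,2,\dots$, each time in the complement of the patches already chosen. This gives infinitely many disjoint patches. Let $Y^{(\ell)}$ be the union of the spaces $Y_i$ from the first $\ell$ stages. We claim that
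\[
\varinjlim_\ell\bH_*(Y^{(\ell)},\rho)\longrightarrow\bH_*(\cH,\rho)
\]
is bijective. The homotopies show that it is onto. Suppose that a sequence of cycles in $Y^{(\ell)}$ bounds chains at some level $\ell'>\ell$. The homotopy of stage $\ell'$ moves the chains into $Y^{(\ell')}$ and keeps the cycles inside $Y^{(\ell)}$. This proves injectivity. So $\bH_*(\cH,\rho)$ is the homology of (\ref{cx}) for the whole infinite family.

It remains to identify this complex. Fix a homomorphism $\pi_1(\Sigma)\to\Gamma$ representing $\rho$, with centralizer $Z_\rho$. The lifts $\tilde u:\widetilde\Sigma\to\widetilde\cN$ of a map $u\in\rho$ that are equivariant for it form one free $Z_\rho$-orbit. Fix a lift $\tilde\omega_i\subset\widetilde\Sigma$ of each disc, and let $\Lambda_i$ be the set of lifts of $v_i$ to $\widetilde\cN$.

If $u=v_i$ on $\omega_i$ for $i\in I$, the restrictions $\tilde u|_{\tilde\omega_i}$ define a point of $(\prod_{i\in I}\Lambda_i)/Z_\rho$. This point depends only on the class in $T_I$. As in Case 1, it also determines that class. Every point occurs, since a homotopy of $u$ can drag each $\tilde u|_{\tilde\omega_i}$ to any prescribed map into $\widetilde\cN$. Hence
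\[
T_I=\Big(\prod_{i\in I}\Lambda_i\Big)\Big/Z_\rho ,
\]
and the gluing maps are the projections. So (\ref{cx}) is the cellular chain complex of
\[
(\Lambda_1*\Lambda_2*\Lambda_3*\cdots)/Z_\rho .
\]
An infinite join of nonempty sets is contractible, and $Z_\rho$ acts freely on its cells. As in Milnor's construction \cite{Mil}, the quotient is a $K(Z_\rho,1)$.\eop

\section{Proof of Theorems~\ref{th1} and~\ref{th3}}
\subsection{Proof of Theorem~\ref{th1}}

\noindent{\bf Finiteness.} Suppose that $u^l$ are infinitely many distinct solutions in $\rho$ with $E(u^l)\le c$. By Lemma~\ref{loc} we can approximate $u^l$ within $1/l$ in $W^{2,2}$ by a critical point of some $E_\ep$, with $\ep<1/l$ and energy at most $c+1$. Any weak limit of these critical points lies in $\rho$, so it misses $\cS$.

By Proposition~\ref{comp} and Lemma~\ref{loc}, a subsequence converges in $W^{2,2}$ to a solution $u\in\rho$. Then $u^l\to u$ in $W^{2,2}$ along this subsequence. Since $\cL_u$ is invertible, this contradicts the inverse function theorem.

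\medskip
\noindent{\bf The relaxed critical points.} Let $c$ be different from the energies of the solutions in $\rho$. Proposition~\ref{comp} and Lemma~\ref{loc} give the following for large $k$. The critical points of $E_{\ep_k}$ of class $\rho$ and energy at most $c$ are exactly the maps $u_{\ep_k}$, where $u\in\rho$ is a solution with $E(u)<c$. Each is nondegenerate of index $\Ind(u)$.

Choose such values $-1=c_0<c_1<\dots\to\infty$, so that each interval $(c_{l-1},c_l)$ contains at most one energy level. Let $m_j^l$ be the number of solutions in $\rho$ of index $j$ at that level. We claim that for large $k$
\begin{equation}\label{rel}
\dim H_j\big(X_k^{c_l}(\rho),X_k^{c_{l-1}}(\rho);\K\big)=m_j^l .
\end{equation}
Classical Morse theory provides one cell for each critical point, and we must check that no two of them cancel. If the level is $e$, all their critical values tend to $e$. By Lemma~\ref{loc}\,iii), each cell is represented by a disc whose boundary lies in $\{E_{\ep_k}\le e-\delta\}$, below all these values. So each cell is a relative cycle, and (\ref{rel}) follows.

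\medskip
\noindent{\bf The pairing.} Write $M_j^l:=M_j^{c_l}(\cH,\rho)$. By (\ref{rel}) and the exact sequences of the pairs, these spaces are finite dimensional and
\begin{equation}\label{count}
m_j^l=\dim\operatorname{coker}\big(M_j^{l-1}\to M_j^l\big)+\dim\ker\big(M_{j-1}^{l-1}\to M_{j-1}^l\big).
\end{equation}
A sequence $0=M_j^0\to M_j^1\to\cdots$ of finite dimensional spaces is a direct sum of interval modules \cite{CB}. Each summand is one-dimensional on an interval of indices, with identity maps there, and is zero elsewhere.

The first term in (\ref{count}) counts the summands of degree $j$ that begin at $l$. The second counts the summands of degree $j-1$ that end at $l-1$. We may therefore label all beginnings and ends bijectively by the solutions. A finite interval of degree $j$ gives a pair of solutions, of indices $j$ and $j+1$ and of increasing energy. An infinite interval gives an unpaired solution of index $j$. The number of infinite intervals of degree $j$ is $\dim\varinjlim_lM_j^l$, which equals $b_j(Z_\rho)$ by Proposition~\ref{top}.

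If $\Sigma$ is a disc we may assume that it is the flat unit disc, by absorbing the conformal factor into $V$. The generator of a finite interval lies in reduced homology. By Lemma~\ref{disc}, reduced homology at level $c$ vanishes at level $c+C_0+\pi\sup V$. Hence $E(u')-E(u)\le C_0+\pi\sup V$ for every pair.\eop

\subsection{Proof of Theorem~\ref{th3}}

We use the theorem of Marino and Prodi \cite{MP}. Let $f$ be a smooth functional on a Hilbert space, bounded below, with the Palais--Smale property and Fredholm Hessians. Then $f$ can be approximated in $C^2$ by Palais--Smale functionals $f'$ whose critical points below a given level are nondegenerate and arbitrarily close to those of $f$. We apply this to $f=E_{\ep_k}$ and the level $c+2$, with $c$ chosen below. Let $X'$ be the part of class $\rho$ of $\{f'\le c'\}$, where $c'$ is a regular value close to $c+1$. Then $X_k^c(\rho)\subset X'\subset X_k^{c+2}(\rho)$.

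Suppose that $b_j(Z_\rho)\ne0$. By Proposition~\ref{top} there is $c$ such that $H_j(X_k^c(\rho))\to H_j(X_k^{c+2}(\rho))$ is nonzero for infinitely many $k$. For these $k$ we have $H_j(X')\ne0$, so $f'$ has a critical point of index $j$ in $X'$.

Suppose instead that $j=1$ and that $\rho$ contains two strictly stable solutions. By Lemma~\ref{loc} they give two nondegenerate local minima of $E_{\ep_k}$. Since $\bH_0(\cH,\rho)$ has dimension one, there is $c$ such that these minima lie in one component of $X_k^c(\rho)$ for infinitely many $k$. Then $f'$ has two local minima in one component of $X'$, and hence a critical point of index one.

In both cases let $f'\to f$. We obtain critical points $u_k$ of $E_{\ep_k}$, of class $\rho$ and bounded energy, with $\Ind(u_k)\le j\le\Ind(u_k)+\Null(u_k)$. By Proposition~\ref{comp} a subsequence converges in $C^1$ to a solution $u\in\rho$. Lemma~\ref{loc}\,i) concludes the proof.\eop

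\section{Proof of Theorem~\ref{th2}}

Let $f_1,f_2,\dots$ be smooth maps $S^2\to\cN$ whose images cover $\cS$. Let $\mathcal B_q$ be the set of data ($\gamma$ or $V$) that admit a solution with $\|u\|_{C^1}\le q$ which is degenerate or meets the image of one of $f_1,\dots,f_q$. By elliptic estimates $\mathcal B_q$ is closed, both in the smooth topology and in the Sobolev topologies used below. Smooth data are dense in the latter. It therefore suffices to prove that the bad data are meagre in $W^{l-1/2,2}$ in case i), and among the $W^{l,2}$ perturbations described below in case ii), for every $l\ge4$.

\medskip
\noindent{\bf Proof of i).} Let $\mathcal M$ be the set of harmonic maps in $W^{l,2}(\Sigma,\cN)$, with no boundary condition. For $u\in\mathcal M$, let $\mathcal K$ be the Dirichlet kernel of $\cL_u$.

The operator $\cL_u:W^{l,2}\to W^{l-2,2}$ is onto. Indeed, its range contains the $L^2$-orthogonal complement of $\mathcal K$. An element of $\mathcal K$ orthogonal to the range has zero Cauchy data by Green's formula, so it vanishes by unique continuation. Thus $\mathcal M$ is a separable Hilbert manifold with tangent space $\ker\cL_u$.

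The trace map $\mathcal M\to W^{l-1/2,2}(\p\Sigma,\cN)$ is Fredholm of index zero. Its regular points are the nondegenerate solutions. By the Sard--Smale theorem \cite{Sm}, all solutions are nondegenerate for generic $\gamma$.

We next show that the evaluation $\ker\cL_u\to T_{u(x)}\cN$ is onto at each interior point $x$. Let $e$ be orthogonal to its image. Then $e\,\delta_x$ annihilates $\mathcal K$, so there is an integrable section $w$ with $\cL_uw=e\,\delta_x$ and $w=0$ on $\p\Sigma$. By Green's formula, $\nabla_\nu w$ is orthogonal to the traces of all Jacobi fields. These traces are exactly the sections orthogonal to the finite dimensional space $\nabla_\nu\mathcal K$. After subtracting an element of $\mathcal K$ from $w$, we thus have $w=\nabla_\nu w=0$ on $\p\Sigma$. Unique continuation on the connected set $\Sigma\setminus\{x\}$ gives $w=0$, so $e=0$.

Consequently, for each $i$, the set
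\[
\big\{(u,x,z)\in\mathcal M\times\operatorname{int}\Sigma\times S^2\ :\ u(x)=f_i(z)\big\}
\]
is a $C^1$ manifold. The trace map on it is Fredholm of index $4-n<0$, so its image is meagre. Finally, a generic $\gamma$ misses the image of $f_i$, because $1+2<n$.

\medskip
\noindent{\bf Proof of ii).} Fix a smooth $V$ and consider the potentials $V(x,y)+b(x)\cdot y$, with $b\in W^{l,2}(\Sigma,\R^m)$. Let $\mathcal M$ be the set of pairs $(u,b)$ such that $u\in W^{l+2,2}(\Sigma,\cN)$ is a solution for this potential.

The linearized equation is $\cL_u\xi+(b')^\top=0$, where $\top$ denotes the part tangent to $\cN$ along $u$. The second term alone is onto. So $\mathcal M$ is a Hilbert manifold and every $\xi$ occurs in a tangent vector. In particular the evaluation at any point is a submersion. The projection $(u,b)\mapsto b$ is Fredholm of index zero, and it is regular exactly at the nondegenerate solutions. We conclude as in i).\eop

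\appendix
\section*{Appendices}

\section{The distance to the target}

\begin{Lm}\label{dist}
Let $v$ be a rescaling, with domain $\Omega$, of a critical point of $E_\ep$ with energy at most $c$. Assume that $|\nabla v|\le M\le M_0$ on $\Omega\cap B_1$. If $\sigma\le\sigma_0(M_0,c)$, then on $\Omega\cap B_{1/2}$
\[
d(v)\le C\sigma^2(M^2+\sigma),\qquad|\Delta v|\le C(M^2+1).
\]
\end{Lm}

\pf{Lemma~\ref{dist}} The function $w:=d(v)$ is $M_0$-Lipschitz and $\int w^2\le Cc\,\sigma^2$. So $w<\delta_0$ on $\Omega\cap B_{3/4}$ for small $\sigma$. There we have $\nabla d\cdot\nabla F=d$ and $\nabla d\cdot\nabla_yV=0$. Let $a_0:=(\min a)^{1/2}$. By (\ref{hess}) and (\ref{resc}),
\[
\Delta w\ge a_0^2\sigma^{-2}w-C_1M^2\qquad\text{where }w>0 .
\]
Moreover $w=0$ on the part of $\p\Omega$ that comes from $\p\Sigma$. Take the origin at a given point of $\Omega\cap B_{1/2}$. On $\Omega\cap B_{1/4}$ compare $w$ with
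\[
\bar w(y):=\frac{C_1\sigma^2M^2}{a_0^2}+\delta_0\,\frac{\cosh(a_0y_1/\sigma)+\cosh(a_0y_2/\sigma)}{\cosh(a_0/(8\sigma))}.
\]
This function satisfies $\Delta\bar w=a_0^2\sigma^{-2}\bar w-C_1M^2$, and $\bar w\ge w$ on the boundary. So $w-\bar w$ has no positive maximum, and $w(0)\le C\sigma^2M^2+Ce^{-a_0/(8\sigma)}$. This gives the first inequality. The second follows from (\ref{resc}).\eop

\section{The relaxed critical points near a solution}

\begin{Lm}\label{loc}
Let $u$ be a solution, and let $u_k$ denote critical points of $E_{\ep_k}$ with $\ep_k\to0$.
\begin{itemize}
\item[i)] If $u_k\to u$ in $W^{1,4}$, then for large $k$
\[
\Ind(u)\le\Ind(u_k)\le\Ind(u_k)+\Null(u_k)\le\Ind(u)+\Null(u).
\]
\item[ii)] If $u$ is nondegenerate, then for small $\ep$ there are critical points $u_\ep$ of $E_\ep$ with $u_\ep\to u$ in $W^{2,2}$ and $E_\ep(u_\ep)\to E(u)$. If $u_k\to u$ in $C^1$ and $\Delta_hu_k$ is bounded, then $u_k=u_{\ep_k}$ for large $k$.
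\item[iii)] In the situation of ii) there is $\delta>0$ with the following property. For small $\ep$, the point $u_\ep$ lies on an embedded disc of dimension $\Ind(u)$ on which it is the unique and nondegenerate maximum of $E_\ep$, and on whose boundary $E_\ep\le E(u)-\delta$.
\end{itemize}
\end{Lm}

\pf{Lemma~\ref{loc}} We use coordinates in which the penalization is quadratic. Split $\zeta\in\R^m$ as $\xi+\eta$, with $\xi$ tangent and $\eta$ normal to $\cN$ at $u(x)$. For small $\zeta$ put
\[
\Phi(x,\zeta):=\exp_{u(x)}\xi+P_\xi\,\eta ,
\]
where $P_\xi$ is the parallel transport in the normal bundle along the geodesic from $u(x)$ to $\exp_{u(x)}\xi$. Then $D_\zeta\Phi(x,0)=\mathrm{Id}$ and $F(\Phi)=|\eta|^2/2$. So
\[
E_\ep(\Phi(\cdot,\zeta))=J(\zeta)+\frac1{2\ep^2}\|\eta\|_{L^2}^2 ,
\]
with $J$ independent of $\ep$. The $L^2$ gradient of $J$ has the form
\[
G(\zeta)=-A(x,\zeta)\,\Delta_h\zeta+g(x,\zeta,d\zeta),\qquad A(x,0)=\mathrm{Id},
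\]
where $A$ and $g$ are smooth and $g$ is a quadratic polynomial in $d\zeta$. Hence $G$ is smooth from a neighbourhood of $0$ in $W^{2,2}\cap W_0^{1,2}$ to $L^2$. Since $u$ is a solution, $G(0)$ is normal. In the splitting $(\xi,\eta)$,
\[
DG(0)=\begin{pmatrix}\cL_u&B\\B^*&\cL^\perp\end{pmatrix}.
\]
The principal part of $DG(0)$ is scalar. So $B$ has order one, and $\cL^\perp$ is self-adjoint with the principal symbol of $-\Delta_h$.

\medskip
\noindent{\bf Proof of i).} Write $u_k=\Phi(\cdot,\zeta_k)$. Then $D^2J(\zeta_k)\to D^2J(0)$ in norm, as forms on $W_0^{1,2}$. We have
\[
2|\langle B^*\xi,\eta\rangle_{L^2}|\le C\ep\|\xi\|^2_{W^{1,2}}+\ep^{-1}\|\eta\|^2_{L^2}.
\]
So the Hessian $q_k$ of $E_{\ep_k}$ at $u_k$ satisfies, for some $c_*>0$,
\[
q_k(\xi,0)=Q_u(\xi)+o(1)\|\xi\|^2_{W^{1,2}},\qquad q_k(\xi,\eta)\ge Q_u(\xi)-o(1)\|\xi\|^2_{W^{1,2}}+c_*\|\eta\|^2_{W^{1,2}}.
\]
For large $k$, the form $q_k$ is thus negative definite on the negative spectral subspace of $\cL_u$. It is positive definite on the sum of the positive spectral subspace and the normal fields, and this sum has codimension $\Ind(u)+\Null(u)$.

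\medskip
\noindent{\bf Proof of ii).} Let $R_\ep:=(\cL^\perp+\ep^{-2})^{-1}$, with Dirichlet conditions. The spectral theorem and elliptic regularity give
\[
\|R_\ep\|_{L^2\to W^{2,2}}\le C,\qquad\|R_\ep\|_{L^2\to W^{1,2}}\le C\ep,\qquad R_\ep f\to0\text{ in }W^{2,2}\text{ for each }f\in L^2 .
\]
Let $S_\ep\zeta:=DG(0)\zeta+\ep^{-2}\eta$. The equation $S_\ep\zeta=(f_1,f_2)$ is equivalent to
\[
\eta=R_\ep(f_2-B^*\xi),\qquad(\cL_u-BR_\ep B^*)\,\xi=f_1-BR_\ep f_2 .
\]
Here $\cL_u$ is invertible and $\|BR_\ep\|_{L^2\to L^2}\le C\ep$. So $S_\ep^{-1}:L^2\to W^{2,2}$ exists and is uniformly bounded for small $\ep$. Moreover $S_\ep^{-1}G(0)\to0$ in $W^{2,2}$, because $G(0)$ is normal.

The critical point equation $G(\zeta)+\ep^{-2}\eta=0$ reads
\begin{equation}\label{fix}
\zeta=-S_\ep^{-1}\big(G(0)+\mathcal R(\zeta)\big),\qquad\mathcal R(\zeta):=G(\zeta)-G(0)-DG(0)\zeta .
\end{equation}
The right side is a contraction of a small ball of $W^{2,2}\cap W_0^{1,2}$, whose radius is independent of $\ep$. Its unique fixed point $\zeta_\ep$ tends to $0$. We put $u_\ep:=\Phi(\cdot,\zeta_\ep)$. Since $\ep^{-2}\eta_\ep=-G(\zeta_\ep)$ is bounded in $L^2$, we get $E_\ep(u_\ep)\to E(u)$.

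Suppose that $u_k\to u$ in $C^1$ with $\Delta_hu_k$ bounded. Then $\zeta_k\to0$ in $C^1$ and $\zeta_k$ is bounded in $W^{2,2}$. The form of $G$ shows that $\mathcal R(\zeta_k)\to0$ in $L^2$. By (\ref{fix}), $\zeta_k\to0$ in $W^{2,2}$. Hence $\zeta_k=\zeta_{\ep_k}$ for large $k$.

\medskip
\noindent{\bf Proof of iii).} Take the maps $\Phi(\cdot,\zeta_\ep+\xi)$, with $\xi$ in a small fixed ball of the negative spectral subspace of $\cL_u$. The penalization is constant on this disc. The function $J$ is uniformly concave on it, and has a critical point at the centre.\eop

\begin{thebibliography}{99}
\bibitem{BeCo} V.~Benci and J.-M.~Coron, The Dirichlet problem for harmonic maps from the disk into the Euclidean $n$-sphere, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 2 (1985).
\bibitem{BrCo} H.~Brezis and J.-M.~Coron, Large solutions for harmonic maps in two dimensions, Comm. Math. Phys. 92 (1983).
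\bibitem{Cha} K.-C.~Chang, Heat flow and boundary value problem for harmonic maps, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 6 (1989).
\bibitem{CB} W.~Crawley-Boevey, Decomposition of pointwise finite-dimensional persistence modules, J. Algebra Appl. 14 (2015).
\bibitem{DG} F.~Da Lio and M.~Gianocca, Morse index stability for the Ginzburg--Landau approximation, arXiv:2406.07317.
\bibitem{DGR} F.~Da Lio, M.~Gianocca and T.~Rivi\`ere, Morse index stability for critical points to conformally invariant Lagrangians, arXiv preprint, December 2022.
\bibitem{Hel} F.~H\'elein, Harmonic Maps, Conservation Laws and Moving Frames, 2nd ed., Cambridge University Press, 2002.
\bibitem{JS} J.~Jost and M.~Struwe, Morse--Conley theory for minimal surfaces of varying topological type, Invent. Math. 102 (1990).
\bibitem{KS1} M.~Karpukhin and D.~Stern, Min-max harmonic maps and a new characterization of conformal eigenvalues, arXiv:2004.04086.
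\bibitem{KS2} M.~Karpukhin and D.~Stern, Existence of harmonic maps and eigenvalue optimization in higher dimensions, arXiv:2207.13635.
\bibitem{Lem} L.~Lemaire, Applications harmoniques de surfaces riemanniennes, J. Differential Geom. 13 (1978).
\bibitem{Li} X.~Li, Energy identity for Ginzburg--Landau approximation of harmonic maps, arXiv:2503.23675.
\bibitem{LiW} Y.~Li and Y.~Wang, A counterexample to the energy identity for sequences of $\alpha$-harmonic maps, Pacific J. Math. 274 (2015).
\bibitem{LW} F.-H.~Lin and C.~Wang, Harmonic and quasi-harmonic spheres, Part II, Comm. Anal. Geom. 10 (2002).
\bibitem{MP} A.~Marino and G.~Prodi, Metodi perturbativi nella teoria di Morse, Boll. Un. Mat. Ital. (4) 11 (1975).
\bibitem{Mil} J.~Milnor, Construction of universal bundles II, Ann. of Math. 63 (1956).
\bibitem{Mo1} J.~D.~Moore, Bumpy metrics and closed parametrized minimal surfaces in Riemannian manifolds, Trans. Amer. Math. Soc. 358 (2006); erratum, 359 (2007).
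\bibitem{Mo2} J.~D.~Moore, Introduction to Global Analysis: Minimal Surfaces in Riemannian Manifolds, Grad. Stud. Math. 187, AMS, 2017.
\bibitem{MS} F.~M\"uller and A.~Schikorra, Boundary regularity via Uhlenbeck--Rivi\`ere decomposition, Analysis (Munich) 29 (2009).
\bibitem{Par} T.~H.~Parker, Bubble tree convergence for harmonic maps, J. Differential Geom. 44 (1996).
\bibitem{Riv} T.~Rivi\`ere, Conservation laws for conformally invariant variational problems, Invent. Math. 168 (2007).
\bibitem{SU} J.~Sacks and K.~Uhlenbeck, The existence of minimal immersions of $2$-spheres, Ann. of Math. 113 (1981).
\bibitem{ScU} R.~Schoen and K.~Uhlenbeck, Boundary regularity and the Dirichlet problem for harmonic maps, J. Differential Geom. 18 (1983).
\bibitem{Sm} S.~Smale, An infinite dimensional version of Sard's theorem, Amer. J. Math. 87 (1965).
\bibitem{St} D.~Stern, Mountain pass energies between homotopy classes of maps, arXiv:1809.03361.
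\bibitem{Uh} K.~Uhlenbeck, Morse theory by perturbation methods with applications to harmonic maps, Trans. Amer. Math. Soc. 267 (1981).
\bibitem{Wh} B.~White, Homotopy classes in Sobolev spaces and the existence of energy minimizing maps, Acta Math. 160 (1988).
\end{thebibliography}

\end{document}
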